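\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\isom}{\cong}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-cofinality of Witt rings of fields]{Witt Rings of Fields are not Cofinal among Abstract Witt Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W(F)$ and $H^\bullet(F)$ be the Witt ring and the mod-$2$ Galois cohomology algebra of a field $F$ of characteristic $\neq2$.
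We construct a countable abstract Witt ring, in the sense of Marshall, which does not embed in $W(F)$ for any $F$.
It satisfies the Arason--Pfister Hauptsatz, and its graded ring is purely quadratic, has the common slot property, and embeds in no $H^\bullet(F)$.
Thus Marshall's realization problem has a negative answer even up to embedding, and the cofinality theorem of Bar-On and Efrat does not extend beyond degree $2$.

The obstruction is an explicit cubic identity, valid in the Galois cohomology of all fields containing $\sqrt{-1}$, which we derive from the Pontryagin square.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All fields in this paper have characteristic $\neq2$.
For a field $F$, let $G_F$ be its absolute Galois group, let $H^\bullet(F)=H^\bullet(G_F,\F_2)$, and let $W(F)$ be its Witt ring.
By the Milnor conjectures (\cite{Voe03}, \cite{OVV07}), $H^\bullet(F)$ is the graded ring of $W(F)$ with respect to the fundamental ideal.
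It is also \textsl{purely quadratic}: it has generators in degree $1$ and defining relations of the form $ab=0$.
One would like to know which rings occur in this way.

The standard proposal for an answer is Marshall's notion of an \textsl{abstract Witt ring} \cite{Mar80}.
Its essential axiom is the \textsl{common slot property}: if $ab=cd$ for elements $a,b,c,d$ of degree $1$, then $ab=at=ct$ for some $t$.
Marshall's realization problem asks whether every abstract Witt ring is isomorphic to some $W(F)$; see \cite[Open Problem 1]{Mar04} and \cite[Ch.~XII, \S8]{Lam05}.

Bar-On and Efrat \cite{BE25} showed that in low degrees there is no obstruction at all to realization up to \textsl{embedding}.
In particular, every alternating $\F_2$-bilinear map embeds in the cup product $H^1(F)\times H^1(F)\to H^2(F)$ of a field containing $\sqrt{-1}$.
This suggests a much weaker form of Marshall's problem: does every abstract Witt ring embed in the Witt ring of a field?
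A positive answer would mean that every universally quantified statement about quadratic forms which holds over all fields is a consequence of Marshall's axioms.
We prove that the answer is negative, and that it stays negative if the Hauptsatz of \cite{AP71} and pure quadraticity are added to the axioms.

\begin{mainthm}
There is a countable abstract Witt ring $R$, with fundamental ideal $I$ and with $2=0$, which has the following properties.
\begin{enumerate}
\item[(a)]
$R$ satisfies the Arason--Pfister Hauptsatz.
The graded algebra $A_\bullet=\bigoplus_kI^k/I^{k+1}$ is purely quadratic and has the common slot property.
Moreover, $|I^3|=2$ and $I^4=0$.
\item[(b)]
For every field $F$, every morphism $R\to W(F)$ vanishes on $I^3$.
If $\sqrt{-1}\in F$, then every graded algebra homomorphism $A_\bullet\to H^\bullet(F)$ vanishes on $A_3$.
\item[(c)]
For some field $F$ there is a morphism $R\to W(F)$ with kernel $I^3$.
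\end{enumerate}
\end{mainthm}

The proof is given in \S\ref{section main}.
As usual, morphisms of Witt rings are required to preserve one-dimensional forms.
As in \cite{BE25}, embeddings of graded algebras are required to preserve the class of $-1$, which is $0$ in $A_\bullet$.
So by (b), neither $R$ nor $A_\bullet$ embeds in the corresponding ring of a field.

In Corollary \ref{Horn} we deduce that Marshall's axioms miss a law of a very simple shape: the vanishing of a certain finite list of $2$-fold Pfister forms implies the vanishing of a certain $3$-fold Pfister form.

The property of fields behind (b) is Theorem \ref{identity}.
Suppose that $\sqrt{-1}\in F$, and take $a_j,b_j\in H^1(F)$, $1\leq j\leq n$.
Consider a multiset of vectors $u\in\{0,1\}^n$, each satisfying $(\sum_ju_ja_j)(\sum_ju_jb_j)=0$.
Let $M_J$ be the number of these vectors whose support contains $J$.
If $4\mid M_J$ for $|J|=1,2$ and $2\mid M_J$ for $|J|=3,4$, then
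\begin{equation}
\label{intro identity}
\sum_{|J|=3}\frac{M_J}{2}\Bigl(\prod_{j\in J}(a_j+b_j)+\prod_{j\in J}a_j+\prod_{j\in J}b_j\Bigr)=0
\quad\text{in } H^3(F).
\end{equation}

It has long been known that splitting quaternion algebras can kill classes of degree $3$ outside the ideal which they generate.
Peyre \cite{Pey95} related such classes to torsion in the Chow group of a product of Severi--Brauer varieties.
For products of conics this torsion was studied by Baek (\cite{Bae13}, \cite{Bae15}), and a related phenomenon in stable cohomology appears in \cite{BBP18}.
The standard examples are Arason invariants \cite{Ara75} of sums of norm forms.
These cannot obstruct an embedding of $R$, because they already vanish in the graded ring of any abstract Witt ring in which the norm forms vanish.
The identity (\ref{intro identity}) lies one power of $2$ deeper.
Its conceptual source is Merkurjev's description \cite{Mer16} of the degree $3$ invariants of semisimple groups, for a quotient of $(\mathrm{SL}_2)^N$ by a doubly even code.
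We do not use this theory, but give a direct proof with $\Z/4$-cochains (\S\S\ref{section Pontryagin}--\ref{section identity}).

To show that (\ref{intro identity}) is independent of the axioms, we isolate a condition on a space of quadratic relations under which common slots can be adjoined indefinitely without destroying a given class of degree $3$ (\S\S\ref{section admissible}--\ref{section closure}).
The iteration is a free completion of the usual kind, like the iteration of generic splitting fields in \cite{BE25}.
In \S\ref{section hypersurface} we obtain, from a cubic hypersurface in $\F_2^{12}$, a finite configuration which satisfies this condition and violates (\ref{intro identity}).

We do not obtain a complete axiomatization, and the case of finite square class groups is not settled here; see Remark \ref{open}.

\section{Abstract Witt rings}
\label{section Witt}
An abstract Witt ring is a commutative ring $R$ together with a subgroup $G_R\leq R^\times$ of exponent $2$, which contains $-1$ and generates $R$ additively, subject to the axioms of \cite[Ch.~4]{Mar80}.
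A \textsl{morphism} $R\to R'$ is a ring homomorphism mapping $G_R$ into $G_{R'}$.
The basic example is $W(F)$ with its group $F^\times/(F^\times)^2$ of one-dimensional forms.
The \textsl{fundamental ideal} $I$ consists of the sums of an even number of elements of $G_R$.
One says that $R$ satisfies the \textsl{Arason--Pfister Hauptsatz} if, for every $k$, a nonzero element of $I^k$ is never a sum of fewer than $2^k$ elements of $G_R$.
For $k\leq2$ this is part of the axioms.

We only need the case $2=0$.
Let $V$ be an $\F_2$-linear space, let $\F_2[V]$ be its group algebra, with basis $[v]$, $v\in V$, and let $\mathfrak m$ be the augmentation ideal.
Put $\pf{a_1,\ldots,a_k}=\prod_i([0]+[a_i])$.
Then
\begin{equation}
\label{group ring}
\pf{a,a}=0,\qquad \pf{a}+\pf{b}=[a]\pf{a+b}=\pf{a+b}+\pf{a,b}.
\end{equation}
The map $a_1\wedge\cdots\wedge a_k\mapsto\pf{a_1,\ldots,a_k}$ identifies $\Lambda^kV$ with $\mathfrak m^k/\mathfrak m^{k+1}$.

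A bilinear map $q\colon V\times V\to W$ has the \textsl{common slot property} if $q(a,b)=q(c,d)$ implies that $q(a,b)=q(a,t)=q(c,t)$ for some $t\in V$.
We will use the following facts from \cite[Ch.~2--4]{Mar80}.

\begin{prop}
\label{Marshall}
Let $q\colon V\times V\to W$ be an alternating $\F_2$-bilinear map with the common slot property.
Let $\mathfrak a$ be the ideal of $\F_2[V]$ generated by all $\pf{a,b}$ with $q(a,b)=0$.
\begin{enumerate}
\item[(a)]
$R=\F_2[V]/\mathfrak a$ is an abstract Witt ring, with $G_R$ the image of $V$.
\item[(b)]
If $\pf{a_1,\ldots,a_k}$ is equal in $R$ to a sum of fewer than $2^k$ elements of $G_R$, then it is zero in $R$.
\end{enumerate}
\end{prop}

\section{Admissible triples}
\label{section admissible}
Let $\Phi\colon V\to\F_2$ be a function, extended linearly to $\F_2[V]$.
We call it \textsl{cubic} if $\Phi(\mathfrak m^4)=0$.
For finite $V$ this means that $\Phi$ is given by a polynomial of degree at most $3$.
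A cubic function induces a linear form $\varphi$ on $\Lambda^3V=\mathfrak m^3/\mathfrak m^4$.
The value of $\varphi$ on a product of three distinct basis vectors is the coefficient of the corresponding monomial in $\Phi$.
We also put
\[
\psi(a,b)=\Phi(\pf{a,b})=\Phi(0)+\Phi(a)+\Phi(b)+\Phi(a+b).
\]
This depends only on $a\wedge b$, and by (\ref{group ring}),
\begin{equation}
\label{twisted}
\psi(a,b+c)=\psi(a,b)+\psi(a,c)+\varphi(a\wedge b\wedge c).
\end{equation}
The maps attached to a cubic function $\Phi'$ will be denoted by $\varphi',\psi'$.

The \textsl{length} of $\lambda\in\Lambda^2V$ is the least number of terms in a presentation $\lambda=\sum_i a_i\wedge b_i$.
It is half the rank of $\lambda$, and does not increase under linear maps.

\begin{defin}
An \textsl{admissible triple} $(V,N,\Phi)$ consists of an $\F_2$-linear space $V$, a subspace $N$ of $\Lambda^2V$, and a cubic function $\Phi$ on $V$, such that:
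\begin{enumerate}
\item[(A1)] $\varphi(V\wedge N)=0$;
\item[(A2)] if $a\wedge b+c\wedge d\in N$, then $\psi(a,b)=\psi(c,d)$.
\end{enumerate}
An \textsl{extension} of it is an admissible triple $(V',N',\Phi')$ with $V\subseteq V'$, $N'\cap\Lambda^2V=N$ and $\Phi'|_V=\Phi$.
A triple is \textsl{finite} if $V$ is finite.
\end{defin}

By the next lemma, once (A1) is known, it suffices to check (A2) on one presentation of each element of $N$ of length at most $2$.

\begin{lem}
\label{presentation}
Assume {\rm(A1)}.
For $\lambda=a\wedge b+c\wedge d\in N$, the sum $\psi(a,b)+\psi(c,d)$ depends only on $\lambda$.
\end{lem}
\begin{proof}
For $\lambda=0$ the sum is $0$.
If $\lambda$ has length $2$, then the $4$-dimensional space $X=\Span(a,b,c,d)$ is determined by $\lambda$, and we compare any two presentations inside $X$.
If $\lambda=e\wedge f\neq0$, we compare with this one-term presentation.
Here we may assume that $a\wedge b$ and $c\wedge d$ are nonzero, and then $X=\Span(a,b,c,d)$ has dimension $3$ and contains $e,f$.

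In both cases $\Lambda^3X=X\wedge\lambda$.
Hence $\Phi$ vanishes on the cube of the augmentation ideal of $\F_2[X]$.
The two sums of Pfister forms under comparison have the same image $\lambda$ in $\Lambda^2X$, so they differ by an element of this cube.
\end{proof}

In the next three propositions, $(V,N,\Phi)$ is a finite admissible triple.

\begin{prop}
\label{slot}
Let $a\wedge b+c\wedge d\in N$.
There are a finite extension $(V',N',\Phi')$ and $t\in V'$ such that $a\wedge b\equiv a\wedge t\equiv c\wedge t\pmod{N'}$.
\end{prop}
\begin{proof}
If $a=0$ or $c=0$, take $t=0$, and if $a=c$, take $t=b$.
So assume that $U=\Span(a,c)$ has dimension $2$.
By (A1), we may define a linear form on $V$ by
\[
\chi(v)=\varphi(a\wedge b\wedge v)=\varphi(c\wedge d\wedge v).
\]
Suppose that $a\wedge x+c\wedge y\in N$.
Apply (A2) to this element, to $a\wedge b+c\wedge d$, and to their sum $a\wedge(b+x)+c\wedge(d+y)$.
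Adding the three equalities and using (\ref{twisted}), we get $\chi(x)=\chi(y)$.
Consequently, there is a linear form $\nu$ on $\Lambda^2V$ with
\[
\nu(N)=0,\qquad \nu(a\wedge v)=\nu(c\wedge v)=\chi(v)\quad(v\in V).
\]
Choose a quadratic form $g$ on $V$ with polar form $\nu$.
After adding a linear form, we may assume that $g(a)=g(c)=\psi(a,b)$.
Then $g(a+c)=\chi(c)=0$.
Writing $b_a=b$, $b_c=d$ and $b_{a+c}=0$, we thus have
\begin{equation}
\label{nu and g}
\nu(x\wedge v)=\varphi(x\wedge b_x\wedge v),\quad g(x)=\psi(x,b_x)\qquad(0\neq x\in U,\ v\in V).
\end{equation}

Let $V'=V\oplus\Span(t)$, and let $N'$ be spanned by $N$, $a\wedge(t+b)$ and $c\wedge(t+d)$.
Then $N'\cap\Lambda^2V=N$, and $x\wedge(t+b_x)\in N'$ for $0\neq x\in U$.
Put $\Phi'(v+\tau t)=\Phi(v)+\tau g(v)$.
For $x,v\in V$ one has $\varphi'(t\wedge x\wedge v)=\nu(x\wedge v)$ and $\psi'(x,t)=g(x)$.
So (A1) follows from $\nu(N)=0$ and (\ref{nu and g}).

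For (A2), let $\lambda\in N'\setminus N$ have length at most $2$.
Then $\lambda=x\wedge(t+v)+y\wedge z$ with $x,v,y,z\in V$.
Indeed, if $t$ occurs in both terms of a presentation, we use
\[
y\wedge(t+v')+y'\wedge(t+v)=(y+y')\wedge(t+v)+y\wedge(v+v').
\]
Necessarily $0\neq x\in U$, and $x\wedge(b_x+v)+y\wedge z\in N$.
By (\ref{twisted}), (\ref{nu and g}) and (A2) for $N$,
\[
\psi'(x,t+v)=g(x)+\psi(x,v)+\nu(x\wedge v)=\psi(x,b_x+v)=\psi(y,z).
\qedhere
\]
\end{proof}

\begin{prop}
\label{linkage}
Let $\xi_1,\xi_2\in\Lambda^2V$ have length at most $1$.
There are a finite extension $(V',N',\Phi')$ and $a,t_1,t_2\in V'$ such that $\xi_j\equiv a\wedge t_j\pmod{N'}$ for $j=1,2$.
\end{prop}
\begin{proof}
If $\xi_1,\xi_2$ are linearly dependent modulo $N$, no extension is needed.
Otherwise, adjoin new basis vectors $a,t_1,t_2$, and let $N'$ be spanned by $N$ and $a\wedge t_j+\xi_j$, $j=1,2$.
Put $t_3=t_1+t_2$ and $\xi_3=\xi_1+\xi_2$.

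For $j=1,2,3$, let $k_j=\psi(y,z)$ if $\xi_j+N$ contains an element $y\wedge z$, and let $k_j=0$ if it does not.
By (A2) this is well defined.
Let $k=k_1+k_2+k_3$.
Choose linear forms $\nu_1,\nu_2$ on $\Lambda^2V/N$ with
\[
\nu_1(\xi_1)=\nu_2(\xi_2)=0,\qquad\nu_1(\xi_2)=\nu_2(\xi_1)=k,
\]
and quadratic forms $g_1,g_2$ on $V$ with these polar forms.
Let the value of $\Phi'$ at $v+\alpha a+\tau_1t_1+\tau_2t_2$ be
\[
\Phi(v)+\sum_{j=1}^2\tau_j\bigl(g_j(v)+\alpha\varphi(\xi_j\wedge v)+\alpha k_j\bigr)+k\alpha\tau_1\tau_2.
\]

On $\Lambda^2V$ one has $\varphi'(a\wedge\cdot)=0$ and $\varphi'(t_j\wedge\cdot)=\nu_j$, so $\varphi'(V'\wedge N)=0$.
The linear form $\varphi'((a\wedge t_1+\xi_1)\wedge\cdot)$ vanishes on $V$ and on $a$.
Its values at $t_1$ and $t_2$ are $\nu_1(\xi_1)=0$ and $k+\nu_2(\xi_1)=0$.
By symmetry, (A1) follows.

An element of $N'\setminus N$ has the form $a\wedge t_j+\xi$ with $1\leq j\leq3$ and $\xi\in\xi_j+N$.
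Its length is one more than that of $\xi$.
If it is at most $2$, then $\xi=y\wedge z$ with $y,z\in V$, and $\psi'(a,t_j)=k_j=\psi(y,z)$.
This gives (A2).
\end{proof}

\begin{prop}
\label{killing}
Let $\omega\in\Lambda^3V$ satisfy $\varphi(\omega)=0$.
There is a finite extension $(V',N',\Phi')$ with $\omega\in V'\wedge N'$.
\end{prop}
\begin{proof}
We may assume that $r=\dim V\geq3$.
Write $\omega=\sum_{j=1}^rv_j\wedge\xi_j$, where $v_1,\ldots,v_r$ is a basis of $V$.
Adjoin new basis vectors $a_s$ and $t_{sj}$, for $1\leq s\leq3$ and $1\leq j\leq r$, with coordinates $\alpha_s$ and $\tau_{sj}$.
Let $N'$ be spanned by $N$ and the elements
\[
\lambda_j=\xi_j+\sum_{s=1}^3a_s\wedge t_{sj},\qquad\mu_s=\sum_{j=1}^rv_j\wedge t_{sj}.
\]
Then $N'\cap\Lambda^2V=N$ and $\omega=\sum_jv_j\wedge\lambda_j+\sum_sa_s\wedge\mu_s$.
Put
\[
\Phi'=\Phi(v)+\alpha_1\sum_j\tau_{1j}\,\varphi(\xi_j\wedge v).
\]
The only nontrivial verifications for (A1) are $\varphi'(\lambda_j\wedge v)=2\varphi(\xi_j\wedge v)=0$ for $v\in V$, and $\varphi'(\mu_1\wedge a_1)=\varphi(\omega)=0$.

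For (A2) it suffices to see that every element of $N'\setminus N$ has length at least $3$.
If it involves some $\lambda_j$, then its image in $\Lambda^2(V'/V)$ has length $3$.
Otherwise it can be written as $\sum_jv_j\wedge t_j'$ with $t_1',\ldots,t_r'$ linearly independent modulo $V$, so it has length $r$.
\end{proof}

\section{A closure construction}
\label{section closure}

\begin{prop}
\label{closure}
Every finite admissible triple with $\varphi\neq0$ has a countable extension $(V,N,\Phi)$ with the following properties, where $A_\bullet=\Lambda^\bullet V/(N)$.
\begin{enumerate}
\item[(a)]
The product $q\colon A_1\times A_1\to A_2$ has the common slot property, $\varphi$ induces an isomorphism $A_3\isom\F_2$, and $A_4=0$.
\item[(b)]
$N$ is spanned by elements of length $1$, so $A_\bullet$ is purely quadratic.
\item[(c)]
The abstract Witt ring $R$ of $q$ satisfies the Arason--Pfister Hauptsatz, $I^4=0$, and $A_\bullet\isom\bigoplus_kI^k/I^{k+1}$.
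\end{enumerate}
\end{prop}
\begin{proof}
For a finite triple there are only finitely many instances of Propositions \ref{slot}, \ref{linkage} and \ref{killing}.
Treating them one after the other, we obtain a finite extension in which all of them are solved.
We repeat this infinitely often and let $(V,N,\Phi)$ be the union.

By Proposition \ref{slot}, $q$ has the common slot property.
By (A1) and Proposition \ref{killing}, $V\wedge N$ is the kernel of $\varphi$.
By Proposition \ref{linkage}, any two values of $q$ are \textsl{linked}, that is, of the form $q(a,t_1)$ and $q(a,t_2)$.
Hence every element of $A_2$ is a value of $q$, and $A_4=0$.
This proves (a).

Let $R=\F_2[V]/\mathfrak a$ be as in Proposition \ref{Marshall}.
If $q(a,b)=q(a,t)$, then $\pf{a,b}+\pf{a,t}=[b]\pf{a,b+t}\in\mathfrak a$.
By the common slot property, the image of $\pf{a,b}$ in $R$ therefore depends only on $q(a,b)$.
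Linkage and (\ref{group ring}) now show that $I^4=0$, and that $q(a,b)\mapsto\pf{a,b}$ is an additive map $A_2\to I^2/I^3$.
Thus the epimorphism $\Lambda^\bullet V\to\bigoplus_kI^k/I^{k+1}$ factors through $A_\bullet$.

Since $\mathfrak a\subseteq\mathfrak m^2$, this epimorphism is bijective in degrees $0$ and $1$.
Its kernel in degree $2$ is the image of $\mathfrak a$ in $\mathfrak m^2/\mathfrak m^3$, which is the span of the elements of length $1$ in $N$.
As this kernel contains $N$, we obtain (b) and $A_2\isom I^2/I^3$.

If $a\wedge b\in N$ and $v\in V$, then by (A1) and (A2),
\begin{equation}
\label{coset sum}
\Phi([v]\pf{a,b})=\psi(a,b)+\varphi(a\wedge b\wedge v)
\end{equation}
is zero.
So $\Phi$ vanishes on $\mathfrak a$, but not on $\mathfrak m^3$.
Hence $I^3\neq0$ and $A_3\isom I^3$.
The unique nonzero element of $I^3$ is a $3$-fold Pfister form, so the Hauptsatz follows from Proposition \ref{Marshall}.
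\end{proof}

\section{The Pontryagin square}
\label{section Pontryagin}
We use normalized continuous inhomogeneous cochains with trivial coefficients, and often write cup products by juxtaposition.
A bar denotes reduction modulo $2$.
Let $\iota\colon\F_2\to\Z/4$ be the inclusion, so that $\iota(f)g=\iota(f\bar g)$.

Let $x,y$ be the coordinate characters of $K=(\Z/4)^2$.
Then $(xy)^2\in H^4(K,\Z/4)$ is the Pontryagin square of $\bar x\bar y$.
As $\bar x^2=\bar y^2=0$ in cohomology, $x^2=\iota(z)$ for some class $z$, and $(xy)^2=-x^2y^2=\iota(z\bar y^2)=0$.
We fix $\sigma\in C^3(K,\Z/4)$ with
\[
d\sigma=x\cup y\cup x\cup y.
\]
Its restrictions to the two factors of $K$ are cocycles.
After subtracting their inflations, we may assume that these restrictions are zero.
For homomorphisms $x,y$ from any group to $\Z/4$, we write $\sigma(x,y)$ for the pullback of $\sigma$.

Now let $G$ be a profinite group such that $e^2=0$ for all $e\in H^1(G,\F_2)$.
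Let $x,y\in\Hom(G,\Z/4)$ satisfy $\bar x\bar y=0$ in $H^2(G,\F_2)$.
Put $w=x\cup y$, and choose $\eta\in C^1(G,\Z/4)$ with $w-d\eta=\iota(z)$ for some cocycle $z$ with values in $\F_2$.
The cochain
\[
\rho=\eta w+w\eta-(d\eta)\eta
\]
satisfies $d\rho=w^2-(w-d\eta)^2=w^2$.
We may therefore define
\[
\gamma(x,y)=[\sigma(x,y)-\rho]\in H^3(G,\Z/4).
\]

\begin{lem}
\label{gamma well defined}
The class $\gamma(x,y)$ is independent of $\eta$.
It is functorial in $G$, and $\gamma(x,0)=\gamma(0,y)=0$.
\end{lem}
\begin{proof}
Replace $\eta$ by $\eta+e$, where $de=\iota(e')$.
Then $\bar e$ is a cocycle, and $e'$ represents its Bockstein $\bar e^2=0$.
Modulo $d(e\eta)=(de)\eta-e\,d\eta$, the cochain $\rho$ changes by
\[
e(w-d\eta)+(w-d\eta)e-(de)e=\iota(\bar ez+z\bar e+e'\bar e),
\]
which is a coboundary.
Functoriality follows.
For the last assertion take $\eta=0$.
\end{proof}

Let $k$ be a field containing a fixed $\sqrt{-1}$.
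We identify $\mu_4$ with $\Z/4$, and write $(\alpha)$ for the Kummer character modulo $4$ of $\alpha$.
The above construction applies to $G=G_F$ for every extension $F$ of $k$.

\begin{prop}
\label{gamma bilinear}
There exists $c\in H^1(k,\Z/4)$ such that $\gamma(x,y)=c\,x\,y$ for all extensions $F/k$ and all $x,y\in H^1(F,\Z/4)$ with $\bar x\bar y=0$.
\end{prop}
\begin{proof}
Let $Y=\Spec k[z^{\pm1},(1-z)^{-1},s^{\pm1},t^{\pm1}]$.
By homotopy invariance and the Gysin sequence, $H^\bullet_{\rm et}(Y,\Z/4)$ is a free module over $H^\bullet(k,\Z/4)$.
A basis consists of the products of one element from each of the sets $\{1,(z),(1-z)\}$, $\{1,(s)\}$ and $\{1,(t)\}$.
This module embeds in the cohomology of $k(Y)$.
The analogous facts hold modulo $2$, and for $\mathbb G_m^2$.
Since $H^2(\pi_1)$ embeds in $H^2_{\rm et}$, the construction of $\gamma$ applies to the fundamental groups of these schemes.
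It yields classes in $H^3_{\rm et}$, which pull back to the corresponding classes $\gamma$ at all field-valued points.

On $\mathbb G_m^2$, the class $\gamma((z),2(t))$ vanishes along $z=1$ and along $t=1$.
Hence it is a multiple of $(z)(t)$.
The same argument applies with the two entries interchanged.
So there are $c_1,c_2\in H^1(k,\Z/4)$ such that
\begin{equation}
\label{square case}
\gamma(x,2y)=c_1xy,\qquad\gamma(2x,y)=c_2xy
\end{equation}
for all $F/k$ and all $x,y\in H^1(F,\Z/4)$.
Doubling once more, we get $2c_1=2c_2=0$.

On $Y$ take $x=(zs^2)$ and $y=((1-z)t^2)$.
Write
\[
\gamma(x,y)-c_1(z)(t)-c_2(s)(1-z)=\delta_0+(z)\delta_1+(1-z)\delta_2,
\]
where the $\delta_i$ involve only $s$ and $t$.
Over $k(s,t)(\!(z)\!)$ one has $(1-z)=0$, and the left-hand side vanishes by (\ref{square case}).
Therefore $\delta_0=\delta_1=0$.
Completing at $z=1$ instead gives $\delta_2=0$.
Thus
\begin{equation}
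\label{gamma on Y}
\gamma(x,y)=c_1(z)(t)+c_2(s)(1-z).
\end{equation}

Over $k(r)(\!(1/z)\!)$, the points $(z,r,r)$ and $(zr^2,1,1)$ of $Y$ give the same pair $x=(zr^2)$, $y=(-zr^2)$.
Hence $c_1(z)(r)+c_2(r)(-z)=0$, and taking residues yields $c_1=c_2$.
As $2c_1=0$ and $-1$ is a square in $k$, we can write $c_1=2c$.
By the Steinberg relation, (\ref{gamma on Y}) now reads $\gamma(x,y)=cxy$.

Finally, let $x=(\alpha)$ and $y=(\beta)$ be as in the statement.
Then $\alpha u^2+\beta v^2=1$ for some $u,v\in F$.
If $uv\neq0$, the pair $x,y$ comes from the point $(\alpha u^2,1/u,1/v)$ of $Y$.
Otherwise $\alpha$ or $\beta$ is a square, and (\ref{square case}) applies.
\end{proof}

\section{A cubic identity}
\label{section identity}
For a function $m\colon\{0,1\}^n\to\Z$ and a subset $J$ of $\{1,\ldots,n\}$, we consider the \textsl{moment}
\[
M_J=\sum_um(u)\prod_{j\in J}u_j.
\]
We call $m$ \textsl{doubly even} if $4\mid M_J$ for $|J|=1,2$, and $2\mid M_J$ for $|J|=3,4$.

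Given elements $a_1,\ldots,a_n,b_1,\ldots,b_n$ of an abelian group, we write $a(u)=\sum_ju_ja_j$ and $b(u)=\sum_ju_jb_j$.
If they belong to a commutative $\F_2$-algebra and $m$ is doubly even, we put
\[
\omega_J=\prod_{j\in J}(a_j+b_j)+\prod_{j\in J}a_j+\prod_{j\in J}b_j,\qquad
\theta_m=\sum_{|J|=3}\frac{M_J}2\,\omega_J.
\]

\begin{thm}
\label{identity}
Let $F$ be a field containing $\sqrt{-1}$, let $a_j,b_j\in H^1(F)$ for $1\leq j\leq n$, and let $m$ be doubly even.
If $a(u)b(u)=0$ whenever $m(u)\neq0$, then $\theta_m=0$ in $H^3(F)$.
\end{thm}

We first express $\iota(\theta_m)$ in terms of $\sigma$.
Recall Steenrod's product $\cup_1$ on $\F_2$-cochains \cite{Ste47}.
It is bilinear and satisfies
\begin{equation}
\label{cup one}
d(f\cup_1g)=df\cup_1g+f\cup_1dg+fg+gf.
\end{equation}
For a $2$-cocycle $f$, the cocycle $f\cup_1f$ represents the Bockstein of $[f]$.
For $2$-cochains $f,f'$ one has
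\begin{equation}
\label{cup one formula}
(f\cup_1f')(g_1,g_2,g_3)=f(g_1g_2,g_3)f'(g_1,g_2)+f(g_1,g_2g_3)f'(g_2,g_3).
\end{equation}

Let $\Gamma=K^n$, and let $a_j,b_j\colon\Gamma\to\Z/4$ be the coordinates of its $j$th factor.
Put $E=\Z^n\otimes\Z^n$, and define an additive map $w$ from $E$ to the $2$-cocycles of $\Gamma$ by $w(e_i\otimes e_j)=a_i\cup b_j$.
For $\lambda_u=u\otimes u$ we then have $w(\lambda_u)=a(u)\cup b(u)$.

The coefficients of the tensor $\sum_um(u)\lambda_u\otimes\lambda_u\in E\otimes E$ are moments $M_J$ with $1\leq|J|\leq4$.
Its diagonal coefficients are moments with $|J|\leq2$.
So if $m$ is doubly even, then
\begin{equation}
\label{T}
\sum_um(u)\lambda_u\otimes\lambda_u=2T,\qquad\bar T=\sum_s(\alpha_s\otimes\beta_s+\beta_s\otimes\alpha_s)
\end{equation}
for a uniquely determined element $\sum_s\alpha_s\wedge\beta_s$ of $\Lambda^2\bar E$.
Put
\[
\tau=\sum_s\bar w(\alpha_s)\cup_1\bar w(\beta_s)\in C^3(\Gamma,\F_2).
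\]
Every $\bar w(\alpha)$ lifts to a $\Z/4$-cocycle, so $\bar w(\alpha)\cup_1\bar w(\alpha)$ is a coboundary.
Hence, modulo coboundaries, $\tau$ depends only on $\bar T$, and depends on it linearly.
By (\ref{cup one}) and (\ref{T}), $d\,\iota(\tau)=\sum_um(u)w(\lambda_u)^2$.
We thus obtain a class
\[
\Theta_m=\Bigl[\sum_um(u)\,\sigma(a(u),b(u))-\iota(\tau)\Bigr]\in H^3(\Gamma,\Z/4).
\]
It depends only on the residues modulo $4$ of the values $m(u)$, $u\neq0$.

\begin{lem}
\label{evaluation}
One has $\Theta_m=\iota(\theta_m)$, where $\theta_m$ is formed from the classes $\bar a_j,\bar b_j\in H^1(\Gamma,\F_2)$.
\end{lem}
\begin{proof}
The chain complex of $\Gamma$ is homotopy equivalent to the $n$th tensor power of $\Z\oplus C$, with $C$ concentrated in positive degrees.
Hence a class in $H^3(\Gamma,\Z/4)$ is determined by its restrictions to the subgroups $K^J$ with $|J|\leq3$.
On both sides of the formula, restriction to $K^J$ amounts to replacing $m$ by its pushforward to $\{0,1\}^J$.
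We may therefore assume that $n\leq3$.

By M\"obius inversion, for $u\neq0$ one has $m(u)\equiv0\pmod4$ if $n\leq2$, and $m(u)\equiv M_{\{1,2,3\}}\pmod4$ if $n=3$.
It remains to treat the case where $n=3$ and $m$ is the constant $2$.
Then $T=\sum_u\lambda_u\otimes\lambda_u$ and $\Theta_m=\iota(\vartheta)$, with
\[
\vartheta=\Bigl[\sum_u\bar\sigma(a(u),b(u))+\tau\Bigr]\in H^3(\Gamma,\F_2).
\]
We must show that $\vartheta=\omega_{\{1,2,3\}}$.

After restriction to a product of two of the three factors, each term in the two sums over $u$ occurs twice, so $\vartheta$ restricts to $0$.
By the K\"unneth formula, $\vartheta$ is a linear combination of the eight products $\bar c_1\bar c_2\bar c_3$ with $c_j\in\{a_j,b_j\}$.
To find the coefficient of such a product, we pull back along the map $\Z^3\to\Gamma$ which sends $e_j$ to the generator dual to $c_j$.
We then evaluate on the fundamental cycle modulo $2$,
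\[
\zeta=\sum_{\pi\in S_3}[e_{\pi(1)}|e_{\pi(2)}|e_{\pi(3)}].
\]

On $\Z^2$, with coordinates $x,y$, consider the $\F_2$-cochain
\[
\sigma_0=x\cup(x\cdot y)\cup y+\tbinom x2\cup y\cup y,
\]
where $x\cdot y$ is the pointwise product.
Since $d(x\cdot y)=x\cup y+y\cup x$ and $d\binom x2=x\cup x$ modulo $2$, we have $d\sigma_0=x\cup y\cup x\cup y$.
As $H^3(\Z^2,\F_2)=0$, we may replace $\bar\sigma$ by $\sigma_0$ in our evaluation.
For every $u$ and $j$, the pair $(a(u),b(u))$ takes at $e_j$ one of the values $(0,0)$, $(1,0)$, $(0,1)$.
Both $x\cdot y$ and $\binom x2$ vanish at these points.
So the sum over $u$ contributes nothing, and the coefficient is $\tau(\zeta)$.

Let $x_1,x_2,x_3$ be the coordinates of $\Z^3$ modulo $2$.
If the $c_j$ are all $a$'s or all $b$'s, then $w$ pulls back to $0$, and the coefficient is $0$.
If $(c_1,c_2,c_3)=(a_1,a_2,b_3)$, then $\bar w$ factors through the projection of $\bar E$ onto the plane spanned by $e_1\otimes e_3$ and $e_2\otimes e_3$.
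Each nonzero vector of this plane is the image of $\lambda_u$ for exactly one $u$.
Hence $\tau$ pulls back, up to a coboundary, to $(x_1\cup x_3)\cup_1(x_2\cup x_3)$.
By (\ref{cup one formula}), this is nonzero on exactly one term of $\zeta$, namely $[e_1|e_2|e_3]$.
Likewise, for $(b_1,b_2,a_3)$ we get $(x_3\cup x_1)\cup_1(x_3\cup x_2)$, which is nonzero only on the term $[e_3|e_2|e_1]$.
Permuting the indices, we see that all six mixed products have coefficient $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{identity}]
By Kummer theory, the given classes lift to homomorphisms $G_F\to\Z/4$, which we denote again by $a_j,b_j$.
They define a homomorphism $G_F\to\Gamma$, along which we pull back $w$, $\tau$ and $\Theta_m$.

Let $D\subseteq\bar E$ be the span of the $\bar\lambda_u$ with $m(u)\neq0$.
Suppose that $\xi,\xi'\colon E\to\Z$ are linear maps whose reductions vanish on $D$.
Then $(\xi\otimes\xi')(2T)=\sum_um(u)\xi(\lambda_u)\xi'(\lambda_u)$ is divisible by $4$.
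Hence $\bar T$ maps to $0$ in $(\bar E/D)^{\otimes2}$, and $\sum_s\alpha_s\wedge\beta_s$ maps to $0$ in $\Lambda^2(\bar E/D)$.
So in (\ref{T}) we may take all $\alpha_s$ in $D$.

By hypothesis, $\bar w(\alpha)$ is a coboundary for every $\alpha\in D$.
We may therefore choose an additive map $\eta\colon E\to C^1(G_F,\Z/4)$ with $d\bar\eta(\alpha)=\bar w(\alpha)$ for all $\alpha\in D$.
Define an additive map $\rho$ on $E\otimes E$ by
\[
\rho(\alpha\otimes\beta)=\eta(\alpha)w(\beta)+w(\alpha)\eta(\beta)-(d\eta(\alpha))\eta(\beta).
\]
For $\alpha\in D$ and $\beta\in\bar E$, we get from (\ref{cup one}) that
\[
\begin{split}
\bar\rho(\alpha\otimes\beta+\beta\otimes\alpha)
&=\bar\eta(\alpha)\bar w(\beta)+\bar w(\beta)\bar\eta(\alpha)+d\bigl(\bar\eta(\beta)\bar\eta(\alpha)\bigr)\\
&=\bar w(\alpha)\cup_1\bar w(\beta)+d\bigl(\bar\eta(\alpha)\cup_1\bar w(\beta)+\bar\eta(\beta)\bar\eta(\alpha)\bigr).
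\end{split}
\]
Thus $\sum_um(u)\rho(\lambda_u\otimes\lambda_u)=\iota(\bar\rho(\bar T))$ differs from $\iota(\tau)$ by a coboundary.
Using Lemma \ref{evaluation} and Proposition \ref{gamma bilinear} (with $k=F$), we conclude that
\[
\iota(\theta_m)=\Theta_m=\sum_{m(u)\neq0}m(u)\,\gamma(a(u),b(u))=c\sum_{i,j}M_{\{i,j\}}\,a_ib_j=0
\]
in $H^3(F,\Z/4)$.

By Merkurjev's theorem \cite{Mer81}, $H^2(F)$ is generated by products of classes of degree $1$.
So the reduction map $H^2(F,\Z/4)\to H^2(F)$ is surjective, and hence $\iota\colon H^3(F)\to H^3(F,\Z/4)$ is injective.
Therefore $\theta_m=0$.
\end{proof}

\begin{exam}
Take $n=3$ and let $m$ be the constant $2$.
The theorem says that if all products $a(u)b(u)$ vanish, then $\omega_{\{1,2,3\}}=0$.
This case is classical.
It follows by applying the Arason invariant to the identity
\[
\sum_u\pf{a(u),b(u)}=\pf{a_1,a_2,a_3}+\pf{b_1,b_2,b_3}+\pf{a_1+b_1,a_2+b_2,a_3+b_3}
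\]
in the group algebra.
The next section gives a function $m$ for which no such argument exists.
\end{exam}

\section{A cubic hypersurface}
\label{section hypersurface}
Consider $\F_2^{12}$ with coordinates $x_{rs}$ and $y_s$, where $1\leq r,s\leq3$.
We call $\{x_{r1},x_{r2},x_{r3}\}$ the $r$th \textsl{row}.
Let
\[
f=\sum_{r=1}^3x_{r1}x_{r2}x_{r3},\qquad S=\{P\in\F_2^{12}\mid f(P)=0\}.
\]
Let $\mathcal P_d$ be the space of polynomial functions on $\F_2^{12}$ of degree at most $d$.
The $n=79$ squarefree monomials of degree at most $2$ form a basis of $\mathcal P_2$, and we use them as the index set of \S\ref{section identity}.
The dual space $L=\mathcal P_2^*$ is thereby identified with $\{0,1\}^n$.
Let $u_P\in L$ be evaluation at the point $P$.
For $r=1,2,3$ we single out the set of indices
\[
J_r=\{x_{r1}y_1,\ x_{r2}y_2,\ x_{r3}y_3\}.
\]

\begin{lem}
\label{measure}
There is a doubly even function $m$, supported on $\{u_P\mid P\in S\}$, such that $M_{J_r}=2$ for $r=1,2,3$.
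\end{lem}
\begin{proof}
On $\{0,1\}^3$, let $\delta$ be the characteristic function of $(1,1,1)$, let $\Delta(p)=(-1)^{3-p_1-p_2-p_3}$, and let $\varepsilon=\delta-\Delta$.
Then $\varepsilon(1,1,1)=0$.
The moments of $\delta,\Delta,\varepsilon$ are $1,1,0$ for the set $\{1,2,3\}$, and they are $1,0,1$ for each of its proper subsets.
Put
\[
m_0=(\delta\otimes\delta\otimes\varepsilon+\delta\otimes\varepsilon\otimes\delta+\varepsilon\otimes\delta\otimes\delta-3\,\varepsilon\otimes\varepsilon\otimes\varepsilon)\otimes\Delta,
\]
where the four factors correspond to the three rows and to $(y_1,y_2,y_3)$.
At a point of its support, either none or two of the rows equal $(1,1,1)$.
So $m_0$ is supported on $S$.

The moment of $m_0$ for a set of variables is zero unless the set contains $y_1,y_2,y_3$.
If it does, the moment is $0,2,1,0$ according as the set contains $0,1,2,3$ complete rows.
In particular, the moment is zero for at most $5$ variables, and even for at most $8$ variables.

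Let $m$ be the pushforward of $m_0$ under $P\mapsto u_P$.
Then $M_J$ is the moment of $m_0$ for the set of variables occurring in the members of $J$.
There are at most $2|J|$ such variables, so $m$ is doubly even.
The variables occurring in $J_r$ are $y_1,y_2,y_3$ and the $r$th row, so $M_{J_r}=2$.
\end{proof}

\begin{lem}
\label{rank two}
Every tensor of rank at most $2$ in $\Span\{u_P\otimes u_P\mid P\in S\}$ is a sum of at most two tensors $u_P\otimes u_P$ with $P\in S$.
\end{lem}
\begin{proof}
Let $\lambda\neq0$ be such a tensor.
As a bilinear form on $\mathcal P_2$ it is given by $\lambda(g,g')=\ell(gg')$, where $\ell$ is a sum of evaluations at points of $S$.
In particular, $\ell$ vanishes on all multiples of $f$.

The symmetric tensors on a plane over $\F_2$ have a basis consisting of the squares of its three nonzero vectors.
So $\lambda$ is the sum of one, two or three such squares, for some plane in $L$.

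Suppose first that all three occur.
Then $\lambda$ is alternating, so $\ell(g)=\ell(g^2)=0$ for $g\in\mathcal P_2$.
Let $h$ be a squarefree monomial of least degree with $\ell(h)=1$.
As $\lambda\neq0$, it has degree $3$ or $4$.
For monomials $g,g'$ of degree $2$ dividing $h$, minimality gives $\lambda(g,h/g')=1$ if $g=g'$, and $\lambda(g,h/g')=0$ otherwise.
Hence $\lambda$ has rank at least $3$, a contradiction.

Thus $\lambda=u\otimes u+v\otimes v$, where $u\neq0$ and $v\neq u$, and possibly $v=0$.
By symmetry, it suffices to show that $u=u_P$ with $P\in S$.
On $\mathcal P_2$ we have $\ell(g)=\lambda(g,g)=u(g)+v(g)$.
Comparing this with $\lambda(g,1)$, we get $u(1)=1$, and also $v(1)=1$ unless $v=0$.
If $u$ and $v$ agreed on $\mathcal P_1$, then $(u+v)(gg')=\lambda(g,g')=0$ for all $g,g'\in\mathcal P_1$, whence $u=v$.
It follows that there is $h\in\mathcal P_1$ with $u(h)=1$ and $v(h)=0$.
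Then
\[
u(g)=\ell(hg),\qquad v(g)=\ell((1+h)g)\qquad(g\in\mathcal P_2).
\]
Since $h^2=h$, we obtain $u(hg')=u(g')$ and $v(hg')=0$ for $g'\in\mathcal P_1$.
Therefore
\[
\ell(hgg')=\lambda(g,hg')=u(g)u(g')\qquad(g\in\mathcal P_2,\ g'\in\mathcal P_1).
\]
For $g\in\mathcal P_1$ this says that $u(gg')=u(g)u(g')$, so $u=u_P$ for some $P\in\F_2^{12}$.
The general case then shows that $\ell(hg)=g(P)$ for every $g\in\mathcal P_3$.
Taking $g=f$ gives $P\in S$.
\end{proof}

\begin{prop}
\label{seed}
Let $V_0$ be the $\F_2$-linear space with basis $a_j,b_j$, where $j$ runs over the $79$ indices, and let
\[
N_0=\Span\{a(u_P)\wedge b(u_P)\mid P\in S\}.
\]
There is a cubic function $\Phi$ on $V_0$ such that $(V_0,N_0,\Phi)$ is admissible and $\varphi(\theta_m)=1$.
Here $m$ is as in Lemma \ref{measure}, and $\theta_m$ is formed in $\Lambda^\bullet V_0$.
\end{prop}
\begin{proof}
Let $p_j,q_j$ be the coordinates dual to $a_j,b_j$.
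For $J=\{i,j,k\}$ put
\[
\Phi_J=p_ip_jq_k+p_iq_jp_k+q_ip_jp_k,
\]
and let $\Phi=\Phi_{J_1}+\Phi_{J_2}+\Phi_{J_3}$.

Let $u\in L$.
The difference of $\Phi_J$ in the direction $b(u)$ is $p_ip_ju_k+p_iu_jp_k+u_ip_jp_k$.
The difference of this function in the direction $a(u)$ is the constant $u_iu_ju_k$, since the linear terms cancel in pairs.
Hence for $P\in S$ and $v\in V_0$,
\[
\Phi\bigl([v]\pf{a(u_P),b(u_P)}\bigr)=(y_1y_2y_3f)(P)=0.
\]
In view of the identity (\ref{coset sum}), this gives (A1), as well as $\psi(a(u_P),b(u_P))=0$.

We may identify $N_0$ with $\Span\{u_P\otimes u_P\mid P\in S\}$, and then length corresponds to rank.
So (A2) follows from Lemmas \ref{rank two} and \ref{presentation}.

Finally, for $|J|=3$ one has $\varphi(\omega_J)=3=1$ if $J$ is one of the $J_r$, and $\varphi(\omega_J)=0$ otherwise.
Therefore $\varphi(\theta_m)=\sum_{r=1}^3M_{J_r}/2=1$.
\end{proof}

\section{The main result}
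\label{section main}

\begin{proof}[Proof of the Main Theorem]
We apply Proposition \ref{closure} to the triple of Proposition \ref{seed}.
This gives $(V,N,\Phi)$, the algebra $A_\bullet$, and a countable abstract Witt ring $R=\F_2[V]/\mathfrak a$, which satisfy (a).
Since $\varphi(\theta_m)=1$, the image of $\theta_m$ is the nonzero element of $A_3$.

\medskip
(b)\quad
Let $\sqrt{-1}\in F$, and let $A_\bullet\to H^\bullet(F)$ be a graded algebra homomorphism.
In $A_2$ we have $a(u)b(u)=0$ whenever $m(u)\neq0$.
By Theorem \ref{identity}, the homomorphism kills $\theta_m$, and hence all of $A_3$.

Now let $F$ be any field, and let $R\to W(F)$ be a morphism.
Then $2=0$ in $W(F)$, so $\sqrt{-1}\in F$.
The morphism induces a linear map $V\to F^\times/(F^\times)^2=H^1(F)$.
If $ab=0$ in $A_2$, then $\pf{a,b}$ maps to a hyperbolic form, so the images of $a$ and $b$ have cup product zero.
As $A_\bullet$ is purely quadratic, the linear map extends to a homomorphism $A_\bullet\to H^\bullet(F)$, and we have just seen that this kills $A_3$.

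A $3$-fold Pfister form over $F$ whose symbol in $H^3(F)$ is zero lies in the fourth power of the fundamental ideal \cite{OVV07}, so it is hyperbolic \cite{AP71}.
Hence every $\pf{x,y,z}$ with $x,y,z\in V$ maps to $0$ in $W(F)$.
These elements generate $I^3$.

\medskip
(c)\quad
By the Main Theorem of \cite{BE25}, there are a field $F$ containing $\sqrt{-1}$ and injective linear maps $A_1\to H^1(F)$ and $A_2\to H^2(F)$ which are compatible with the products.
The resulting ring homomorphism $\F_2[V]\to W(F)$ kills $\mathfrak a$, and so defines a morphism $R\to W(F)$.
The induced map of graded rings is injective in degrees $0$, $1$ and $2$.
Thus the kernel is contained in $I^3$, and by (b) it equals $I^3$.
\end{proof}

The failure is witnessed by a single universal sentence.

\begin{cor}
\label{Horn}
There are a finite $\F_2$-linear space $U$ and elements $c_1,d_1,\ldots,c_l,d_l,x,y,z$ of $U$ with the following property.
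The implication
\[
\pf{c_1,d_1}=\cdots=\pf{c_l,d_l}=0\quad\Longrightarrow\quad\pf{x,y,z}=0
\]
holds in $W(F)$, for every field $F$ containing $\sqrt{-1}$ and every homomorphism $U\to F^\times/(F^\times)^2$, but it fails in $R$ for some homomorphism $U\to G_R$.
\end{cor}
\begin{proof}
Choose $x,y,z\in V$ with $\varphi(x\wedge y\wedge z)=1$, so that $\pf{x,y,z}\neq0$ in $R$.
By Proposition \ref{closure}, we can write $\theta_m+x\wedge y\wedge z=\sum_iv_i\wedge c_i\wedge d_i$ with $c_i\wedge d_i\in N$.
Add to the pairs $(c_i,d_i)$ the pairs $(a(u_P),b(u_P))$ with $P\in S$.
Let $U$ be spanned by $V_0$ and all the vectors involved.
The premises of the implication hold in $R$.
Over a field containing $\sqrt{-1}$ they imply that $xyz=\theta_m=0$ in $H^3(F)$, by Theorem \ref{identity}.
As above, $\pf{x,y,z}$ is then hyperbolic.
\end{proof}

\begin{rem}
\label{open}
We leave two questions open.
First, we do not determine all the universal laws which Marshall's axioms miss.
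Second, our construction does not produce a finite group $G_R$.
When $G_R$ is finite, Marshall's elementary type conjecture \cite{Mar04} predicts that $R$ is the Witt ring of a field.
The Galois-theoretic elementary type conjecture, which concerns fields, was recently proved by Pstr\k{a}gowski \cite{Pst26}.
The Main Theorem shows that a proof of the abstract version will have to use finiteness even to obtain an embedding in the Witt ring of a field.
\end{rem}

\begin{thebibliography}{OVV07}

\bibitem[Ara75]{Ara75}
J.~Kr.\ Arason, \textit{Cohomologische Invarianten quadratischer Formen}, J.\ Algebra \textbf{36} (1975), 448--491.

\bibitem[AP71]{AP71}
J.~Kr.\ Arason and A.\ Pfister, \textit{Beweis des Krullschen Durchschnittsatzes f\"ur den Wittring}, Invent.\ Math.\ \textbf{12} (1971), 173--176.

\bibitem[Bae13]{Bae13}
S.\ Baek, \textit{Codimension 2 cycles on products of projective homogeneous surfaces}, arXiv:1307.0669.

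\bibitem[Bae15]{Bae15}
S.\ Baek, \textit{Chow groups of products of Severi--Brauer varieties and invariants of degree 3}, arXiv:1502.03023.

\bibitem[BE25]{BE25}
T.\ Bar-On and I.\ Efrat, \textit{Cofinality of Galois cohomology within purely quadratic graded algebras}, arXiv preprint, May 2025.

\bibitem[BBP18]{BBP18}
F.\ Bogomolov, C.\ B\"ohning and A.\ Pirutka, \textit{On stable cohomology of central extensions of elementary abelian groups}, arXiv:1809.11023.

\bibitem[Lam05]{Lam05}
T.~Y.\ Lam, \textit{Introduction to Quadratic Forms over Fields}, Graduate Studies in Mathematics, vol.\ 67, Amer.\ Math.\ Soc., 2005.

\bibitem[Mar80]{Mar80}
M.\ Marshall, \textit{Abstract Witt Rings}, Queen's Papers in Pure and Applied Mathematics, vol.\ 57, Queen's University, Kingston, 1980.

\bibitem[Mar04]{Mar04}
M.\ Marshall, \textit{The elementary type conjecture in quadratic form theory}, Contemp.\ Math.\ \textbf{344} (2004), 275--293.

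\bibitem[Mer81]{Mer81}
A.~S.\ Merkurjev, \textit{On the norm residue symbol of degree 2}, Dokl.\ Akad.\ Nauk SSSR \textbf{261} (1981), 542--547.

\bibitem[Mer16]{Mer16}
A.~S.\ Merkurjev, \textit{Degree three cohomological invariants of semisimple groups}, J.\ Eur.\ Math.\ Soc.\ \textbf{18} (2016), 657--680.

\bibitem[OVV07]{OVV07}
D.\ Orlov, A.\ Vishik and V.\ Voevodsky, \textit{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann.\ of Math.\ \textbf{165} (2007), 1--13.

\bibitem[Pey95]{Pey95}
E.\ Peyre, \textit{Products of Severi--Brauer varieties and Galois cohomology}, Proc.\ Sympos.\ Pure Math.\ \textbf{58}, Part 2 (1995), 369--401.

\bibitem[Pst26]{Pst26}
P.\ Pstr\k{a}gowski, \textit{The Elementary Type Conjecture is true}, arXiv:2612.34634.

\bibitem[Ste47]{Ste47}
N.~E.\ Steenrod, \textit{Products of cocycles and extensions of mappings}, Ann.\ of Math.\ \textbf{48} (1947), 290--320.

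\bibitem[Voe03]{Voe03}
V.\ Voevodsky, \textit{Motivic cohomology with $\mathbf{Z}/2$-coefficients}, Publ.\ Math.\ IH\'ES \textbf{98} (2003), 59--104.

\end{thebibliography}

\end{document}
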